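\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lip}[1]{\|#1\|_{W^{1,\infty}}}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{The threshold for no blow-up by radial It\^o noise\\ in the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bagnara, Maurelli and Xu proved that the It\^o noise $c(1+\Lip{u}^2)^{\beta/2}u\,dW$ prevents blow-up in the Euler equations if $\beta>1/2$, or if $\beta=1/2$ and $c$ is large. We show that the exponent $1/2$ is optimal in three dimensions: for every $\beta<1/2$ and every $c$, there are smooth initial data which blow up with probability arbitrarily close to one. We also prove that a noise $f(u)u\,dW$ gives global strong well-posedness in $C^{1,\alpha}$ and in $H^s$, $s\ge3$, as soon as $f^2$ is at least twice the maximal stretching rate of $u$, up to an additive constant. The factor two is optimal in the H\"older scale.
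\end{abstract}

\section{Introduction}

We study the incompressible Euler equations with a radial It\^o noise,
\begin{equation}\label{SE}
du+\mathcal P[u\cdot\nabla u]\,dt=f(u)\,u\,dW_t,
\end{equation}
on a smooth, bounded, simply connected domain $D\subset\R^3$ with the slip boundary condition. Here $\mathcal P$ is the Leray projector and $W$ is a real Brownian motion. Bagnara, Maurelli and Xu \cite{BMX} considered
\begin{equation}\label{power}
f(u)=c\,(1+\Lip{u}^2)^{\beta/2},\qquad c>0.
\end{equation}
They obtained a unique global strong solution in $H^s$ for integers $s\ge4$ and data in $H^{s+1}$, provided that $\beta>1/2$, or that $\beta=1/2$ and $c$ exceeds a constant depending on $D$ and $s$. Our purpose is to find how strong the noise has to be.

\textbf{Deterministic Euler equations:} Local well-posedness and the continuation criterion of Beale, Kato and Majda are classical \cite{EM,BB,Koch,BKM,Fer}. Singularities in $C^{1,\alpha}$ were constructed by Elgindi \cite{Elg}, and later by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} and by Shkoller \cite{Shk}, among others. Blow-up from smooth data was shown by Chen and Hou \cite{CH} in a periodic cylinder, by OpenAI \cite{OAI} on $\R^3$ (see the exposition \cite{Zhe}), and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC} on the torus. The mere existence of a singularity does not decide our question, because a fast singularity generates a large noise and is suppressed by it. We need singularities that form almost as slowly as possible.

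\textbf{No blow-up by noise:} Glatt-Holtz and Vicol \cite{GV} obtained global solutions with high probability for a large linear noise. For superlinear noise, almost sure non-explosion was proved in general frameworks by Ren, Tang and Wang \cite{RTW}, by Tang and Wang \cite{TW}, and in \cite{BMX}. Subsequent work includes a Stratonovich version \cite{Bag}, pseudo-differential and discontinuous noise \cite{KTW}, and the Navier--Stokes equations \cite{BZZ}. These results give sufficient conditions, typically through a Lyapunov function of a Sobolev norm. We know of no earlier result showing that such a condition is sharp for \eqref{SE}.

\textbf{Main result and idea of the proof:} Let $\Lambda(u)$ be the supremum over $D$ of the largest eigenvalue of the strain $\frac12(\nabla u+\nabla u^T)$. Our results read informally as follows; the precise statements are Theorems \ref{thm:global}--\ref{thm:const}.
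\begin{itemize}
\item[i)] \textit{If $f^2\ge2\Lambda-K$ for some constant $K$, then \eqref{SE} has a unique global strong solution in $C^{1,\alpha}$ and in $H^s$, $s\ge3$, with no loss of derivatives. This covers \eqref{power} with $\beta=1/2$ and $c\ge\sqrt2$, on every domain.}
\item[ii)] \textit{On every domain, the noise \eqref{power} with $\beta<1/2$ fails to prevent blow-up from $C^\infty$ data, however large $c$ is.}
\item[iii)] \textit{The constant $2$ in i) cannot be lowered in the H\"older scale.}
\end{itemize}

The solution of \eqref{SE} has the form $u_t=Y_t\,v(\int_0^tY_r\,dr)$, where $v$ is the deterministic solution and $Y$ is an exponential local martingale. Division by $Y$ is the transformation used for linear noise in \cite{GV}. This representation gives access to pointwise estimates along particle paths, and these prove i). It also reduces ii) and iii) to deterministic singularities with the rates $\Lip{v}\le(T-t)^{-1-o(1)}$ and $\Lambda(v)\le(1+\epsilon)(T-t)^{-1}$, respectively.

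These two singular solutions are auxiliary, and we construct them by building on known methods. For iii) we follow the backward construction with vortex layers of \cite{CMZ}, tuning the profile of the layers to the limiting rate. For ii) we use the scheme of \cite{OAI,ABC}. From these works we take the amplification of Craik--Criminale waves \cite{CC} by a shear, the asymmetric wave profile, and the solution of the linearized equations with two endpoint conditions under an upper bound on the pressure Hessian (compare \cite{Bre}). The iteration of approximate solutions with slowly increasing order is as in \cite{ABC}. To control the rate, we add the waves in cycles of three.

\textbf{Organization of the paper:} Section 2 states the results. Section 3 proves i), and deduces ii) and iii) from two deterministic propositions. These are proved in Sections 4 and 5. The estimates for adding one wave are postponed to the Appendix.

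\section{Assumptions and Main Results}

Matrices carry the operator norm, and
\[
\Lip{u}=\sup_D|u|+\sup_D|\nabla u|,\qquad \Lambda(u)=\sup_{x\in D}\max_{|e|=1}e\cdot\nabla u(x)e .
\]
We write $\mathcal C^{1,\alpha}$, $0<\alpha<1$, and $\mathcal H^s$, $s\in\mathbb N$, for the divergence-free fields tangent to $\partial D$ in $C^{1,\alpha}(\overline D)$ and $H^s(D)$. For such fields $0\le\Lambda(u)\le\Lip u$. Note that $\mathcal H^3\subset\mathcal C^{1,1/2}$.

\begin{assumption}\label{ass}
We have $f(u)=\varphi(\Lip u,\Lambda(u),\|\curl u\|_\infty)$, where $\varphi:[0,\infty)^3\to\R$ is locally Lipschitz.
\end{assumption}

\begin{definition}
A local solution is an adapted process $(u_t)_{t<\tau}$ of divergence-free fields tangent to $\partial D$, with continuous paths in $C^1(\overline D)$, which satisfies the integral form of \eqref{SE} in $L^2(D)$ before the stopping time $\tau$. It is maximal if $\int_0^\tau\Lip{u_t}dt=\infty$ on $\{\tau<\infty\}$, global if $\tau=\infty$ a.s., and strong if it is adapted to the augmented filtration of $W$.
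\end{definition}

\begin{theorem}[Global Existence]\label{thm:global}
Under Assumption \ref{ass}, every $u_0\in\mathcal C^{1,\alpha}$ gives a pathwise unique maximal solution. It is strong and locally bounded in $\mathcal C^{1,\alpha}$. If $u_0\in\mathcal H^s$, $s\ge3$, its paths are continuous in $\mathcal H^s$. The solution is global if, for some constant $K$ and all $u$,
\begin{equation}\label{cond}
f(u)^2\ge2\Lambda(u)-K.
\end{equation}
\end{theorem}

We call $v_0$ \emph{explosive} if the lifetime of the solution with $u_0=y_0v_0$ satisfies $\Prob(\tau\le t)\to1$ as $y_0\to\infty$, for every $t>0$.

\begin{theorem}[Optimal Exponent]\label{thm:exp}
On every $D$ there is a divergence-free $v_0\in C^\infty(\overline D)$, tangent to $\partial D$, which is explosive for every $f$ satisfying Assumption \ref{ass} and
\[
f(u)^2\le K(1+\Lip u^{p})\quad\text{for some $K>0$ and }0<p<1 .
\]
\end{theorem}

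\begin{theorem}[Optimal Constant]\label{thm:const}
Let $D$ be the unit ball. Let $f$ satisfy Assumption \ref{ass} and
\[
f(u)^2\le\kappa_1\Lambda(u)+\kappa_2\Lip u+K(1+\|\curl u\|_\infty),
\]
where $\kappa_1,\kappa_2,K\ge0$ and $\kappa_1+2\kappa_2<2$. Then there are $\alpha>0$ and an explosive $v_0\in\mathcal C^{1,\alpha}$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[a)] For \eqref{power}, all solutions are global if $\beta>1/2$, or if $\beta=1/2$ and $c\ge\sqrt2$. If $\beta<1/2$, there is a smooth explosive datum. If $\beta=1/2$ and $c<1$, there is an explosive datum of H\"older class in the ball.
\item[b)] Let $f(u)=c(1+\Lambda(u)^2)^{\beta/2}$ with $c>0$. The solution is global for all $D$, all $\alpha$ and all $u_0\in\mathcal C^{1,\alpha}$ if and only if either $\beta>1/2$, or $\beta=1/2$ and $c\ge\sqrt2$.
\end{itemize}
\end{corollary}

\begin{remark}
Two questions about \eqref{power} at $\beta=1/2$ are not settled here. For H\"older data we locate the critical intensity only within $[1,\sqrt2]$; these two numbers depend on our choice of the $W^{1,\infty}$-norm. For data in $\mathcal H^s$ we do not decide the range $c<\sqrt2$, since the datum of Theorem \ref{thm:const} is only shown to be in $\mathcal C^{1,\alpha}$.
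\end{remark}

\section{Global Solution, Pathwise Uniqueness and Blow-up}

We recall the classical deterministic theory \cite{EM,BB,Koch,BKM,Fer}. For $v_0\in\mathcal C^{1,\alpha}$, the Euler equations have a maximal solution $v\in C([0,T_*);C^1)$, which is unique among Lipschitz solutions. Both $v$ and the pressure gradient $\nabla p$ are locally bounded in $C^{1,\alpha}$. With $C$ depending on $v_0$,
\begin{equation}\label{class}
\begin{gathered}
\|v(t)\|_{C^{1,\alpha}}\le C\exp\Big(C\int_0^t\Lip v\Big),\\
\Lip v\le C(1+\|\curl v\|_\infty)\log(e+\|v\|_{C^{1,\alpha}}).
\end{gathered}
\end{equation}
If $T_*<\infty$, then $\int_0^{T_*}\Lip v=\infty$. If $v_0\in\mathcal H^s$, $s\ge3$, then $v\in C([0,T_*);\mathcal H^s)$.

\begin{lemma}\label{lem:time}
Let Assumption \ref{ass} hold and let $y_0>0$. The system
\begin{equation}\label{SDE}
dY=f(Yv(\theta))\,Y\,dW,\qquad d\theta=Y\,dt,\qquad (Y_0,\theta_0)=(y_0,0),
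\end{equation}
has a unique maximal strong solution in $(0,\infty)\times[0,T_*)$, with lifetime $\tau$. The process $u_t=Y_tv(\theta_t)$, $t<\tau$, is the unique maximal solution of \eqref{SE} with $u_0=y_0v_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
Along particle paths, $v$ and $\nabla v$ have the time derivatives $-\nabla p$ and $-(\nabla v)^2-\nabla^2p$. These are bounded on compact time intervals. Hence $\Lip{v(\theta)}$, $\Lambda(v(\theta))$ and $\|\curl v(\theta)\|_\infty$ are locally Lipschitz in $\theta$, although $v$ need not be Lipschitz with values in $C^1$. Thus \eqref{SDE} has locally Lipschitz coefficients. By the product rule, $u$ solves \eqref{SE}.

Set $Q_t=\int_0^tf(u_r)^2dr$. On a possibly enlarged probability space there is a Brownian motion $B$ such that
\begin{equation}\label{DDS}
Y_t=y_0\exp\big(B(Q_t)-Q_t/2\big).
\end{equation}
In particular, $Y$ has bounded paths. If $\tau<\infty$ and $\theta_{\tau-}<T_*$, then $Q_{\tau-}<\infty$ and $Y$ has a positive limit, which contradicts maximality. Therefore, on $\{\tau<\infty\}$, we have $\theta_{\tau-}=T_*<\infty$ and $\int_0^\tau\Lip u\,dt=\int_0^{T_*}\Lip v\,d\theta=\infty$.

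Conversely, let $u$ be any local solution, and define $Y$ by $dY=f(u)Y\,dW$, $Y_0=y_0$. The It\^o formula shows that $w=u/Y$ solves $\partial_tw+Y\mathcal P[w\cdot\nabla w]=0$. Deterministic uniqueness gives $w_t=v(\theta_t)$ with $\theta_t=\int_0^tY<T_*$. So $(Y,\theta)$ solves \eqref{SDE}, and pathwise uniqueness follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By Lemma \ref{lem:time}, only the last assertion remains. We argue on $\{\tau<\infty\}$, and $C$ denotes finite random constants. Let $L(\theta)=\int_0^\theta\Lambda(v)$ and $B^*(q)=\max_{[0,q]}B$. The vorticity equation gives $\|\curl v(\theta)\|_\infty\le Ce^{L(\theta)}$. By \eqref{cond} and \eqref{DDS},
\[
L(\theta_t)=\int_0^t\Lambda(u_r)\,dr\le\frac{Q_t}2+C,\qquad Y_te^{L(\theta_t)}\le Ce^{B(Q_t)}.
\]
The strain is traceless, so its norm is at most $2\Lambda(v)$. With conservation of energy, this gives $\Lip v\le C(\Lambda(v)+e^L)$. Hence
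\[
\int_0^{\theta_t}\Lip v\le CL(\theta_t)+C\int_0^tY_re^{L(\theta_r)}dr\le C(1+Q_t)e^{B^*(Q_t)}.
\]
Inserting this into \eqref{class}, we obtain
\begin{equation}\label{key}
\Lip{u_t}\le C(1+Q_t)\,e^{B(Q_t)+B^*(Q_t)}.
\end{equation}
The left side is unbounded on $[0,\tau)$, so $Q_{\tau-}=\infty$.

The events $\{B+B^*\le-2^{j/2}\text{ on }[2^j,2^{j+1}]\}$ all have the same positive probability. Since Brownian scaling is ergodic, a.s.\ infinitely many of them occur. Thus the set $\mathcal E=\{q:(1+q)e^{B(q)+B^*(q)}\le1\}$ has infinite measure. On the other hand, $f(u_t)$ is bounded when $Q_t\in\mathcal E$, by \eqref{key}. Therefore
\[
|\mathcal E|=\int_0^\tau\mathbf 1_{\mathcal E}(Q_t)f(u_t)^2dt\le C\tau<\infty .
\]
This contradiction shows that $\tau=\infty$ a.s.
\end{proof}

\begin{lemma}\label{lem:blow}
Let $T=T_*\le1$ and $0<\gamma'<\gamma<1$. Suppose that, for all large $R$,
\[
\frac{T-\theta}{y}f(yv(\theta))^2\le2\gamma'\qquad\text{whenever }y\ge R(T-\theta)^\gamma .
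\]
Then $v_0$ is explosive.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:blow}]
Let $y_0>R$, $Z=Y(T-\theta)^{-\gamma}$ and $\epsilon=\gamma/\gamma'-1$. The drift of $Z^{-\epsilon}$ is
\[
\epsilon Z^{-\epsilon}\Big(\frac{1+\epsilon}2f(u)^2-\frac{\gamma Y}{T-\theta}\Big),
\]
which is non-positive while $Z\ge R$. By the maximal inequality for non-negative supermartingales, $Z$ reaches $R$ with probability at most $(R/y_0)^\epsilon$. If it does not, then $\dot\theta\ge R(T-\theta)^\gamma$ on $[0,\tau)$, which forces $\tau\le((1-\gamma)R)^{-1}$. Since $R$ can be arbitrarily large, the claim follows.
\end{proof}

We apply the lemma to the following two solutions.

\begin{proposition}\label{prop:C}
Let $D$ be the unit ball and $0<\epsilon<1$. There are $\alpha>0$ and $v_0\in\mathcal C^{1,\alpha}$ with $T_*=1$ and
\[
\Lambda(v(t))\le\frac{1+\epsilon}{1-t},\qquad\Lip{v(t)}\le\frac{2+\epsilon}{1-t},\qquad\|\curl v(t)\|_\infty\le\frac{\epsilon}{1-t}.
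\]
\end{proposition}

\begin{proposition}\label{prop:A}
On every $D$ there is a smooth datum $v_0$ with $T=T_*\le1$ such that $\Lip{v(t)}\le C_\epsilon(T-t)^{-1-\epsilon}$ for every $\epsilon>0$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:exp} and \ref{thm:const}]
If $y\ge R(T-\theta)^\gamma$, then $(T-\theta)/y\le1/R$.

For Theorem \ref{thm:exp}, take $v$ from Proposition \ref{prop:A} and $\gamma=(1-p)/2$. Then $\Lip{v(\theta)}^p\le C(T-\theta)^{\gamma-1}$, so the left side in Lemma \ref{lem:blow} is at most $K/R+CR^{p-1}$. This tends to zero as $R\to\infty$.

For Theorem \ref{thm:const}, take $v$ from Proposition \ref{prop:C}. The left side is now at most $\kappa_1(1+\epsilon)+\kappa_2(2+\epsilon)+K\epsilon+K/R$. For small $\epsilon$ and large $R$, this is below $2\gamma'$ for some $\gamma'<1$, and any $\gamma\in(\gamma',1)$ works.
\end{proof}

\section{Optimality of the Constant}

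The rest of the paper is deterministic, and notation is local to each section. As in \cite{CMZ}, we start from the singular time and reverse time at the end.

\begin{proof}[Proof of Proposition~\ref{prop:C}]
We consider axisymmetric flows without swirl, in cylindrical coordinates $(r,z)$, whose vorticity $\omega e_\theta$ is odd in $z$. The quotient $\omega/r$ and the measure $\omega\,dr\,dz$ are transported. The Biot--Savart field of $\omega e_\theta$ in $\R^3$ has gradient $\lambda[\omega]E$ at the origin, where
\[
E=\operatorname{diag}(-1,-1,2),\qquad\lambda[\omega]=\frac34\iint\frac{r^2z\,\omega}{(r^2+z^2)^{5/2}}\,dr\,dz .
\]
Put $\kappa=1+\epsilon/4$ and $m=2/\kappa\in(1,2)$. We choose, in this order, a small $\eta$, a large $\sigma_*$, a cutoff $\chi$, a small $R$, and a small $\delta$ with $1/\delta\in\mathbb N$. Constants $c,C$ do not depend on $\delta$ or on the integer $J$ below, and the constants in $O(\eta)$ are absolute.

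Let $\Omega=\psi(r)\operatorname{sgn}(z)|z|^{(m-1)/3}\chi(|z|)$ with $0\le\psi\in C_c^\infty(1,2)$. After transport by $(r,z)\mapsto(e^{-\sigma}r,e^{2\sigma}z)$, the value of $\lambda$ is
\[
G(\sigma)=\frac34\iint\frac{r^2z\,\Omega}{(e^{-2\sigma}r^2+e^{4\sigma}z^2)^{5/2}}\,dr\,dz .
\]
If $\chi\equiv1$, the substitution $z=e^{-3\sigma}z'$ gives $G(\sigma)=e^{-m\sigma}$ after normalizing $\psi$. We may thus fix $\chi\in C_c^\infty((0,\infty);[0,1])$ such that $G(\sigma)\le e^{-m\sigma}$ always, and $G(\sigma)\ge(1-\eta)e^{-m\sigma}$ on $[0,\sigma_*]$.

For $J>1/\delta$, let $w$ be the smooth Euler solution with vorticity $\sum_{j=0}^J\omega_j$, where each $\omega_j/r$ is transported and
\[
\omega_j(0,x)=\delta s_j\,\Omega(4^jx/R),\qquad s_j=e^{\delta j}.
\]
Set $\lambda_j=\lambda[\omega_j]\ge0$ and $\sigma_j(t)=\int_0^t\sum_{i<j}\lambda_i$. We assume that, up to a time $t\le1$, every trajectory starting in the support of $\omega_j(0)$ satisfies
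\begin{equation}\label{boot}
\int_0^t\Big(|\nabla w-\dot\sigma_jE|+\Big|\frac{w^r}r+\dot\sigma_j\Big|+\Big|\frac{w^z}z-2\dot\sigma_j\Big|\Big)\le\frac\eta{20},
\end{equation}
and we improve this bound to $C\delta$.

\emph{Step 1: the strain.} Let $\ell_j=\delta s_je^{-m\sigma_j}$ and $L_j=\sum_{i<j}\ell_i$. By \eqref{boot}, $\lambda_j\le(1+\eta)\ell_j$, and $\lambda_j\ge(1-2\eta)\ell_j$ if $\sigma_j\le\sigma_*$. We claim that
\begin{equation}\label{sig}
|\dot\sigma_j-L_j|\le3\eta L_j,\qquad 0\le j\le J+1.
\end{equation}
For $j\le1/\delta$ we have $\sigma_j\le6\le\sigma_*$, so \eqref{sig} holds. It also follows that $L_j\ge c$ for $j\ge1/\delta$. Together with $\ell_{i-1}\ge e^{-\delta}\ell_i$, this gives $\max_{i<j}\ell_i\le C\delta L_j$ for $j\ge1/\delta$. If \eqref{sig} holds for all indices below such a $j$, then
\[
\dot L_j=-m\sum_{i<j}\ell_i\dot\sigma_i=-\frac{1+O(\eta)}\kappa\Big(L_j^2-\sum_{i<j}\ell_i^2\Big)=-\frac{1+O(\eta)}\kappa L_j^2 .
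\]
Hence
\begin{equation}\label{Lj}
L_j(t)=\frac{1+O(\eta)}{L_j(0)^{-1}+t/\kappa},\qquad cs_j\le L_j(0)\le s_j .
\end{equation}
In particular, $\sigma_i=(\kappa+O(\eta))\log(1+tL_i(0)/\kappa)$ for $1/\delta\le i<j$. If $\sigma_i>\sigma_*$ for some $i<j$, then, with absolute constants,
\[
ts_i\ge ce^{\sigma_*/3},\qquad \ell_i\le C\delta t^{-1}(ts_i)^{-1/2},\qquad L_j\ge c/t .
\]
The sum of all such $\ell_i$ is at most $Ce^{-\sigma_*/6}L_j\le\eta L_j$. This proves \eqref{sig} by induction.

Since $\kappa>1$, the quantities $\mu_j=\delta s_je^{-\sigma_j}(1+\sigma_j)$ now satisfy
\begin{equation}\label{mu}
\mu_j\le C\delta s_j(1+ts_j)^{-(1+\kappa)/2},\qquad\mu_j\le C\delta/t,\qquad\int_0^t\mu_j\le C\delta .
\end{equation}

\emph{Step 2: the errors.} By \eqref{boot}, $|x|$ is comparable to $\rho_j=R4^{-j}e^{2\sigma_j}$ on the support of $\omega_j$. Since $\sigma_{j+1}-\sigma_j=\int\lambda_j\le C\delta$, we have $\rho_{j+1}\le\rho_j/2$. For small $R$, all supports lie in $\{|x|\le1/2\}$. On the support of $\omega_j$, the differential of the inverse flow is bounded by $Ce^{2\sigma_j}$. Thus
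\begin{equation}\label{om}
\|\omega_j\|_\infty\le C\delta s_je^{-\sigma_j},\qquad\|\nabla(\omega_je_\theta)\|_\infty\le C\delta s_je^{4\sigma_j}/\rho_j .
\end{equation}
Let $w_j$ be the Biot--Savart field of $\omega_je_\theta$ in $\R^3$. The logarithmic bound for singular integrals gives $|\nabla w_j|\le C\mu_j$. Away from the support we use the kernel directly, and obtain
\[
|\nabla w_j(x)-\lambda_jE|\le C\mu_j\min\{1,|x|/\rho_j\},\qquad|\nabla w_j(x)|\le C\mu_j\min\{1,(\rho_j/|x|)^3\}.
\]
The field $w-\sum w_j$ is the harmonic gradient which restores the boundary condition. Its $C^1$ norm is at most $C\sum\mu_j\rho_j^3\le C\delta$. Therefore, where $|x|$ is comparable to $\rho_j$,
\[
|\nabla w-\dot\sigma_jE|\le C\sum_i2^{-|i-j|}\mu_i+C\delta .
\]
The quotients $w^r/r$ and $w^z/z$ are averages of $\partial_rw^r$ and $\partial_zw^z$ over the segments joining $x$ to the axis and to the plane $z=0$. On the support of $\omega_j$, $|z|$ is comparable to $\rho_j$, so the first segment stays in the region just considered. On the second, the average of $|\nabla w_i|$ is at most $C\mu_i\rho_i/\rho_j$ for $i\ge j$. Hence the same bound holds for all three terms in \eqref{boot}. By \eqref{mu} their integral is at most $C\delta$. A continuity argument shows that $w$ exists on $[0,1]$ and satisfies \eqref{boot} there.

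\emph{Step 3: the limit.} For any $x$, let $j$ be the number of indices $i$ with $\rho_i>|x|$. The bounds above give
\[
|\nabla w(x)-\dot\sigma_jE|\le C\delta/t,\qquad0\le\dot\sigma_j\le(\kappa+O(\eta))/t,\qquad|w|\le C\delta .
\]
For $t\ge t_1>0$, \eqref{mu} and \eqref{om} give $\|\omega_j\|_\infty\le C(t_1)s_j^{(1-\kappa)/2}$ and $\|\nabla(\omega_je_\theta)\|_\infty\le C5^j$. By interpolation and Schauder estimates, $w$ is bounded in $C^{1,\alpha}$ on $[t_1,1]$, uniformly in $J$, for some $\alpha>0$ independent of $t_1$. Along a subsequence $J\to\infty$ we obtain a solution $w$ on $(0,1]$ with the same bounds. By \eqref{Lj}, it satisfies $|\nabla w(t,0)|\ge1/t$. The matrix $-E$ is symmetric, with largest eigenvalue $1$ and norm $2$. Hence $v(t)=-w(1-t)$ has the required properties.
\end{proof}

\section{Optimality of the Exponent}

In this section we prove Proposition \ref{prop:A}. Each cycle of the construction adds three waves. The first is a strong shear. The second bends the streamlines of this shear on a much shorter time scale. The third is a stronger shear along the bent streamlines, and it amplifies the waves of the next cycle.

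Let $A(t)$ be a traceless matrix, and put $H=-\dot A-A^2$. A \emph{covector} of $A$ is a solution of $\dot\xi=-A^T\xi$. A \emph{wave} of $A$ is a pair of non-zero vectors $(\xi,b)$, where $\xi$ is a covector and
\[
b\cdot\xi=0,\qquad\dot b=-Ab+\pi\xi,\qquad\pi=2\,\xi\cdot Ab/|\xi|^2 .
\]
Its frame is $p=\xi/|\xi|$, $q=b/|b|$, $n=p\times q$. Writing $A_{pq}=p\cdot Aq$ and so on, we have
\begin{equation}\label{frame}
\begin{gathered}
\dot p=-A_{pq}q-A_{pn}n,\qquad\dot q=A_{pq}p-A_{nq}n,\qquad\dot n=A_{pn}p+A_{nq}q,\\
\tfrac d{dt}\log(|b||\xi|)=A_{nn}.
\end{gathered}
\end{equation}
Define $\omega$ by $\omega\times x=(A-A^T)x$, and let $\eta=\xi\times b$ and $\mu=\omega\cdot\xi$. Direct differentiation gives
\begin{equation}\label{eta}
\dot\eta=A\eta+\mu b,\qquad|\dot\mu|\le|H-H^T||\xi| .
\end{equation}
Moreover, the covectors of $A+b\otimes\xi$ are
\begin{equation}\label{cov}
\zeta+N\xi,\qquad\text{where $\zeta$ is a covector of $A$ and }\dot N=-\zeta\cdot b .
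\end{equation}

Let $0\in D$ and $T\le1$. A \emph{flow} is a family $\Phi\in C^2([0,T];C^\infty(\overline D))$ of volume-preserving diffeomorphisms of $\overline D$ with $\Phi(0,a)=a$. We associate with it
\[
u=\dot\Phi\circ\Phi^{-1},\quad X=\nabla\Phi,\quad A=\dot XX^{-1},\quad H=-\ddot XX^{-1},\quad F=\mathcal P[X^T\ddot\Phi].
\]
The velocity $u$ solves the Euler equations with the force $(X^{-T}F)\circ\Phi^{-1}$. With $H_+=\max_{|e|\le1}e\cdot He$, we set
\[
\cB(\Phi)=\sup_a\int_0^T(T-t)H_+(t,a)\,dt,\qquad
[\Phi]_{j,K}=\max_{\substack{i\le2\\1\le i+|\alpha|\le j}}\frac{\sup|\partial_t^i\partial_a^\alpha\Phi|}{K^{i+|\alpha|}} .
\]
Given an integer $M$, let $S=M^3$. We call $\Phi$ an \emph{$(M,K)$-flow} if $[\Phi]_{S,K}\le1$ and $\sup_t\|F\|_{L^2}\le K^{-2M}$. The next proposition is proved in the Appendix.

\begin{proposition}\label{prop:ins}
Let $M\ge M_0$, an absolute constant, and let $K$ be large in terms of $M$, $D$ and $\operatorname{dist}(0,\partial D)^{-1}$. Let $\Phi$ be an $(M,K)$-flow with $\cB(\Phi)\le1/4$. Then $|H-H^T|\le1/K$. Let $(\xi,b)$ be a wave of $A(\cdot,0)$ on $[t_0,T]$ with $|b||\xi|\le K$, and assume one of the following:
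\begin{itemize}
\item[a)] $|b||\xi|\le K^{-S}$ at $t_0$, and $|b||\xi|\ge1$ at $T$;
\item[b)] $t_0=0$ and $T\sup|A(\cdot,0)|\le1$.
\end{itemize}
Then there is an $(M,K')$-flow $\Phi'$, with $K'=K^{2M}$, which has these properties.
\begin{itemize}
\item[i)] For each label $a$, up to an error at most $1/K$ on $[0,T]$, the pair $(A',H')(\cdot,a)$ equals either $(A,H)(\cdot,a)$ or
\[
(A,H)(\cdot,0)+s\,\mathbf 1_{[t_0,T]}\,(b\otimes\xi,\,-\pi\,\xi\otimes\xi)\quad\text{for some }s\in[0,1].
\]
For $a=0$ the second alternative holds with $s=1$.
\item[ii)] $\sup_t\|F'\|_{L^2}\le(K')^{-2M-2}$, and $[\Phi']_{j,K'}\le C_{j,M}K^{-1}[\Phi]_{j,K}$ for every $j$.
\item[iii)] In case a), $\|u'-u\|_{C^1}\le1/K$ on $[0,t_0]$, and $\|u'(0)-u(0)\|_{C^j}\le1/K$ for $j\le\sqrt M$.
\end{itemize}
\end{proposition}

We fix large absolute constants $C_1\ll C_2$ and put
\[
\Gamma=(\log K)^2,\qquad\varepsilon=\Gamma^{-C_1},\qquad h=\Gamma^{C_2},\qquad\delta=h^{-1/2}.
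\]
The symbol $\asymp$ means comparability with absolute constants. We write $x\lesssim y$ if $x\le\Gamma^Cy$, where $C$ may depend on $C_1$ but not on $C_2$. A quantity is \emph{negligible} if it is at most $1/K$ times some fixed power of $\Gamma$.

\begin{definition}\label{def:amp}
An $(M,K)$-flow is an amplifier of rate $\lambda\in[1,\sqrt K]$ if $I=[T-\Gamma/\lambda,T]\subset[0,T]$ and the following holds at the label $0$. Use $\lambda(t-T)\in[-\Gamma,0]$ as the time, and divide $A$ by $\lambda$ and $H$ by $\lambda^2$. Then there are a traceless matrix $B(t)$ and a wave $(\xi_0,b_0)$ of $B$ such that
\[
|A-B-b_0\otimes\xi_0|\le\varepsilon^2,\quad|B|\le\Gamma\varepsilon,\quad|\dot B|\le\Gamma\varepsilon^2,\quad|H|\le\Gamma\quad\text{on }[-\Gamma,0].
\]
At time $0$, in the frame of this wave, $|b_0||\xi_0|=1/\varepsilon$, $B_{pq}=\varepsilon$ and $|B_{nq}|\le\varepsilon^2$.
\end{definition}

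In the next two lemmas $A$ is the matrix of an amplifier, in the rescaled time $t\in[-\Gamma,0]$.

\begin{lemma}\label{lem:first}
The propagator of the covector equation of $A$ has norm $\lesssim1$ in both time directions. There are a wave $(\xi_1,b_1)$ and a covector $\zeta$ of $A$ such that, in the frame of this wave,
\begin{gather}
|\xi_1|\asymp1,\qquad g:=|b_1||\xi_1|\asymp he^t,\qquad A_{pq}\asymp\varepsilon,\notag\\
\zeta_q=1+t+o(1),\qquad|\zeta_p|+|\zeta_n|\lesssim\delta+|t|,\notag\\
N(t):=1+\int_t^0\zeta\cdot b_1\asymp1+h|t|e^t+\delta h\min\{|t|,1\}.\label{N}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Within this proof we use the frame of $(\xi_0,b_0)$. The sign $\approx$ means equality up to $\Gamma^C\varepsilon$, with $C$ independent of $C_1$. By \eqref{frame}, on the whole interval,
\[
\varepsilon|b_0||\xi_0|\approx1,\qquad B_{pq}/\varepsilon\approx1,\qquad B_{nq}/\varepsilon\approx0 .
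\]
Write a covector as $(P,\varepsilon Q,R)$. Up to errors $\approx0$ in the coefficients, its equation is $\dot P=-Q$, $\dot Q=0$, $\dot R=0$. This gives the bound on the propagator, and a covector $\xi_1$ with $(P,Q,R)\approx(1,0,1)$.

Write $b_1=(\varepsilon U,V,\varepsilon W)$, so that $PU+QV+RW=0$. Again up to errors $\approx0$ in the coefficients,
\[
\xi_1\cdot Ab_1/\varepsilon=\pi/\varepsilon=V,\qquad\dot U=-2V+\pi/\varepsilon=-V,\qquad\dot V=-U .
\]
Start from $V=-U=he^{-\Gamma}$ at $t=-\Gamma$. Gronwall's lemma gives $(U,V,W)/(he^t)\approx(-1,1,1)$, which proves the first line of estimates.

Let $\zeta=\zeta^0+\delta\zeta^1$, where $\zeta^0,\zeta^1$ are the covectors with $\zeta^0(0)=b_1(0)/|b_1(0)|$ and $\zeta^1(0)=n(0)/\varepsilon$. The coordinates $(P,Q,R)$ of $\varepsilon\zeta^0$ and $\varepsilon\zeta^1$ are $\approx(-t,1,0)$ and $\approx(0,0,1)$. With $\eta$ and $\mu$ those of the wave $(\xi_1,b_1)$, we find
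\[
\frac{\zeta^0\cdot b_1}{he^t}\approx1+t,\qquad\frac{\zeta^1\cdot b_1}{he^t}\approx1,\qquad\frac{\varepsilon\,\zeta^0\cdot\eta}{he^t}\approx t,\qquad\varepsilon\mu\approx1 .
\]
The second line follows from the first two relations, the choice of $\zeta(0)$, and $|A|+|\zeta|\lesssim1$. Integration gives \eqref{N} for $t\ge-1/2$. For $t\le-1/2$ we use \eqref{eta}: we have $\frac d{dt}(\zeta^0\cdot\eta)=\mu\,\zeta^0\cdot b_1$, the derivative $\dot\mu$ is negligible, and $\zeta^0\cdot\eta=0$ at time $0$. Hence, up to a negligible error, $\int_t^0\zeta^0\cdot b_1=-\zeta^0\cdot\eta/\mu\asymp h|t|e^t$.
\end{proof}

From now on $(p,q,n)$ is the frame of $(\xi_1,b_1)$. By \eqref{N},
\begin{equation}\label{Nint}
\int_{-\Gamma}^0\frac{dt}N\lesssim\delta,\qquad\int_{-\Gamma}^0\frac gN\,dt\lesssim1,\qquad\frac{g(s)^2}{N(s)}\le C\frac{g(t)^2}{N(t)}\quad\text{for }s\le t .
\end{equation}
We call a covector \emph{flat} if it equals $\nu\kappa$, where $\nu\asymp1$ or $\nu\asymp N$, and
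\[
\kappa=(1,\sigma,\tau),\qquad|\sigma|\le C,\qquad|\sigma|+|\tau|\lesssim1/N,\qquad|\tau|\lesssim\delta .
\]
A wave with such a covector is \emph{flat} if
\[
b\otimes\xi=k\,\mathbf d\otimes\kappa,\qquad\mathbf d=(-\sigma-\tau\rho,1,\rho),\qquad|\rho|\lesssim\delta,\qquad|k|\le Cg .
\]
The wave $(\xi_1,b_1)$ is flat, with $\sigma=\tau=\rho=0$.

\begin{lemma}\label{lem:flat}
Let $A'=A+\sum_jb_j\otimes\xi_j$ up to a negligible error, with one or two flat waves in the sum. Every flat covector $\xi$ of $A'$ belongs to a flat wave $(\xi,b)$ of $A'$ with $k\asymp g$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Write $b=V\mathbf d$ and $\eta=\xi\times b$, so that $\eta_n=\nu V(1+\sigma^2+\sigma\tau\rho)$. Start at $t=-\Gamma$ with $\rho=0$ and $\eta_n=g$. We argue as long as $|\rho|\le\sqrt\delta$ and $1/2\le\eta_n/g\le2$. Then $\nu V\asymp g$ and $|\eta_p|+|\eta_q|\lesssim\sqrt\delta\,g$.

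Both $b$ and $\eta$ are orthogonal to $\kappa$, the vector $\xi_j\times b_j$ is orthogonal to $\kappa_j$, and $|\kappa-\kappa_j|\lesssim1/N$. Hence, with $\mu$ and $\pi$ computed from $A'$,
\[
|\kappa_j\cdot b|\lesssim\frac VN,\qquad|\kappa_j\cdot\eta|\lesssim\frac gN,\qquad\frac{|\mu|}\nu+\frac{|\pi|\nu}V\lesssim1+\frac gN .
\]
We take the $n$-components of \eqref{eta} and of the equation for $b$, and use \eqref{frame}. Up to negligible errors in the coefficients,
\begin{align*}
\dot\eta_n&=A_{nn}\eta_n+(A_{np}+A_{pn})\eta_p+2A_{nq}\eta_q+\textstyle\sum_jk_j\rho_j\,\kappa_j\cdot\eta+\mu V\rho,\\
\dot b_n&=-A_{nn}b_n+(A_{pn}-A_{np})b_p-\textstyle\sum_jk_j\rho_j\,\kappa_j\cdot b+\pi\nu\tau .
\end{align*}
Since $\dot g=A_{nn}g$, it follows that
\[
\Big|\frac d{dt}\frac{\eta_n}g\Big|\lesssim\sqrt\delta\Big(1+\frac gN\Big),\qquad
\Big|\frac d{dt}(gb_n)\Big|\lesssim\Big(\frac1N+\delta+\frac{\delta g}N\Big)\frac{g^2}\nu .
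\]
Now $|gb_n|\asymp|\rho|g^2/\nu$. By \eqref{Nint}, we get $|\eta_n/g-1|\lesssim\sqrt\delta$ and $|\rho|\lesssim\delta$. For large $C_2$ these bounds improve the assumed ones, so they hold on $[-\Gamma,0]$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $\Phi$ be an amplifier of rate $\lambda$, with $\cB(\Phi)\le1/8$, $M\ge M_0$, and $K$ large in terms of $M$. Three applications of Proposition \ref{prop:ins}-a), with $t_0=\min I$, give an amplifier $\Phi^+$ with
\[
K^+=K^{8M^3},\qquad\Gamma^3\le\lambda^+/\lambda\le\Gamma^{C_3},\qquad\cB(\Phi^+)\le\cB(\Phi)+1/\Gamma .
\]
Here $C_3$ is absolute. In the original time, the three waves satisfy $|b||\xi|\le\lambda\Gamma^{C_3}$ on $I$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
In the rescaled time, each wave below has size at most $\Gamma^{C_3}e^t$, and size at least $1$ at $t=0$. Since $e^{-\Gamma}=K^{-\log K}$, the size hypotheses of the proposition hold for all three insertions. We check the bound on $\cB$ along the way. Let $A_1$ and $A_2$ be the matrices at the label $0$ after one and two insertions. By \eqref{cov} and Duhamel's formula, their covector propagators are bounded by powers of $\Gamma$. So the errors in Proposition \ref{prop:ins}-i) change the covectors below only negligibly.

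\emph{Step 1: the waves.} The first wave is $(\xi_1,b_1)$. The matrix $A_1$ has a covector
\[
\xi_2=\nu\kappa_2=\nu(1,\sigma,\tau)
\]
negligibly close to $\zeta+N\xi_1$. Since $\delta+|t|\lesssim\delta N$, Lemma \ref{lem:first} shows that it is flat, with $\nu\asymp N$, $|\sigma|\le C(1+|t|)/N$ and $\sigma(0)\asymp1$. We multiply the wave of Lemma \ref{lem:flat} by $-c_0$, where $c_0>0$ is a small absolute constant. This gives the second wave,
\[
b_2\otimes\xi_2=-c_0k_2\,\mathbf d_2\otimes\kappa_2,\qquad k_2\asymp g .
\]
Next, $A_2$ has a covector $\xi_3$ negligibly close to $\xi_1+N'\xi_2$, where $N'(t)=-\int_{-1}^t\xi_1\cdot b_2$. We have
\[
|N'(t)|\le Cc_0\Big|\int_{-1}^t\frac{h(1+|s|)e^s}{N(s)^2}\,ds\Big|\le\frac{Cc_0}{N(t)} .
\]
For $t\ge-1$ this follows from $N\asymp1+h|t|$. For $t\le-1$ it follows from $N\asymp\delta h+h(2+|t|)e^t$, because the derivative of the right side is $h(1+|t|)e^t$. Thus $\xi_3$ is flat with $|\xi_3|\asymp1$. Up to a negligible error, $\kappa_3=(1,\gamma\sigma,\gamma\tau)$ with $|\gamma(t)|\le Cc_0$. The third wave $(\xi_3,b_3)$ is a positive multiple, fixed in Step 3, of the wave given by Lemma \ref{lem:flat}.

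\emph{Step 2: the pressure.} Using $g\delta^2\le C$, we compute
\begin{align*}
\kappa_2\cdot A_1\mathbf d_2&=A_{pq}-g\sigma^2+e_2,\\
\kappa_3\cdot A_2\mathbf d_3&=A_{pq}+\big(c_0k_2(1-\gamma)^2-g\gamma^2\big)\sigma^2+e_3,
\end{align*}
where $|e_2|+|e_3|\lesssim|\sigma|+\delta$. For $t\le-1$ we have $|\sigma|\lesssim\delta$. For $t\ge-1$ we use $|\sigma|\le\delta(1+h\sigma^2)$. In both cases the errors are $o(A_{pq}+g\sigma^2)$. For small $c_0$ we conclude that
\begin{equation}\label{sign}
\kappa_2\cdot A_1\mathbf d_2\le2A_{pq},\qquad\kappa_3\cdot A_2\mathbf d_3\asymp A_{pq}+g\sigma^2 .
\end{equation}
So the first and third waves have $\pi>0$, and each increases $\cB$ by at most $1/K$. In the second alternative of Proposition \ref{prop:ins}-i), the first two waves together change the quadratic form $H(\cdot,0)$ by at most
\[
-2gA_{pq}\,p\otimes p+Cc_0\,gA_{pq}\,\kappa_2\otimes\kappa_2\le CgA_{pq}(\sigma^2+\tau^2)\operatorname{Id}.
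\]
The integral defining $\cB$ is invariant under the rescaling of time, and
\[
\int_{-\Gamma}^0|t|\,gN^{-2}dt\le C\int_{-\Gamma}^0N^{-1}dt\lesssim\delta .
\]
Hence the total increase of $\cB$ is at most $1/\Gamma$, after each of the insertions.

\emph{Step 3: the new amplifier.} We have $\Gamma^+=(2M)^6\Gamma\le\Gamma^2$, so $\varepsilon^2\le\varepsilon^+\le\varepsilon$. Also $|A_2|\le Ch$, and $|\dot A_2|\le Ch^2$ by the formula for the change of $H$. Let $(p_3,q_3,n_3)$ be the frame of the third wave at $t=0$. By \eqref{sign}, $g_*:=p_3\cdot A_2q_3\asymp h$. Flatness gives $|n_3-n|\lesssim\delta$ and $|A_2^Tn|\lesssim\delta h$. Hence $|n_3\cdot A_2q_3|\lesssim\delta g_*$, and this is at most $\varepsilon^+g_*$ if $C_2$ is large. Choose
\[
|b_3||\xi_3|(0)=g_*/(\varepsilon^+)^2,\qquad\lambda^+=\lambda g_*/\varepsilon^+ .
\]
In the new time scale, Definition \ref{def:amp} holds with $B=\varepsilon^+A_2/g_*$ and the third wave.
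\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
We first construct an amplifier. Take $M=M_0$ and a large $K$. Compute $\Gamma$ and $\varepsilon$ from $K^{2M}$, and put $T=\Gamma\varepsilon$. Fix a divergence-free field in $C_c^\infty(D)$ whose gradient is $e_1\otimes e_2$ at some point, and solve the Euler equations backward from this field at time $T$. After a translation, the particle arriving at that point has the label $0$. For large $K$ we obtain an $(M,K)$-flow with $F=0$ and $\cB\le CT^2$. The wave with $\xi(T)=e_1$ and $b(T)=\varepsilon^{-2}e_2$ has $\pi>0$ on $[0,T]$. By Proposition \ref{prop:ins}-b), it gives an amplifier $\Phi_0$ of rate $1/\varepsilon$ with $\cB(\Phi_0)\le1/16$.

We iterate Lemma \ref{lem:cycle} and obtain amplifiers $\Phi_n$ with parameters $M_n,K_n,\Gamma_n,\lambda_n$ and intervals $I_n$. The bound $\cB\le1/8$ persists, since $\Gamma_n$ grows at least geometrically. While $M$ is kept fixed, Proposition \ref{prop:ins}-ii) shows that $[\Phi_n]_{j,K_n}\to0$ for every $j$. So $\Phi_n$ eventually becomes an $(M+1,K_n)$-flow, with $K_n$ as large as we wish. We may therefore arrange that $M_n\to\infty$ and $M_n\le M_0+n$. Since $\Gamma_{n+1}=(2M_n)^6\Gamma_n$ and $|I_{n+1}|\le|I_n|/\Gamma_n^2$, we then have
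\begin{equation}\label{scales}
\log\Gamma_n=o(n^2),\qquad|I_n|\le e^{-cn^2}.
\end{equation}

By Proposition \ref{prop:ins}-iii), the initial velocities converge in $C^\infty(\overline D)$, and the velocities converge in $C^1$, locally uniformly on $[0,T)$. The forces tend to zero in $L^2$. Thus the limit $v$ is the Euler solution with a smooth datum, and $T_*\ge T$. At the left endpoint of $I_n$ we have $\|\nabla v\|_\infty\ge\lambda_n$, so $T_*=T$. For $t\in I_n\setminus I_{n+1}$, parts i) and iii) of the proposition give
\[
\|\nabla v(t)\|_\infty\le C+3\sum_{j\le n}\lambda_j\Gamma_j^{C_3}\le C\lambda_n\Gamma_n^{C_3}\le\frac{C\,\Gamma_n^{C_3+1}}{T-t}.
\]
By \eqref{scales}, $\Gamma_n^{C_3+1}\le C_\epsilon|I_n|^{-\epsilon}\le C_\epsilon(T-t)^{-\epsilon}$. Conservation of energy gives the same bound for $\|v\|_\infty$.
\end{proof}

\section{Appendix}

The following proof adapts the correction scheme of \cite{OAI,ABC} to a bounded domain and to the integrated bound on $H_+$.

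\begin{proof}[Proof of Proposition~\ref{prop:ins}]
In a power $K^C$, the exponent is absolute; in particular it does not depend on $M$. Multiplicative constants may depend on $M$, on $D$ and on the number of derivatives, but not on $K$. Put $k=K^M$.

Extend the wave to $[0,T]$. Keeping $b\otimes\xi$ fixed, normalize $\xi=X^{-T}m$ with $|m|=1$. Let $\Pi$ be the orthogonal projection onto $m^\perp$. For $b=Xz$, the wave equation becomes
\begin{equation}\label{amp}
z\in m^\perp,\qquad\Pi\cL z=0,\qquad\text{where }\cL z=X^T(X\dot z+2\dot Xz).
\end{equation}

\emph{Step 1: a dominant wave.} We work at the label $0$. Since $\eta\cdot(A-A^T)b=\mu|b|^2$, equation \eqref{eta} gives, for every wave,
\[
\frac d{dt}(\eta\cdot A\eta)=|\dot\eta|^2-\eta\cdot H\eta .
\]
Integrate over $[t_1,t_2]$, and use $|\eta(t)|^2\le2|\eta(t_2)|^2+2(T-t)\int_{t_1}^{t_2}|\dot\eta|^2$ and $\cB\le1/4$. We obtain $\int_{t_1}^{t_2}|\dot\eta|^2\le K^C(|\eta(t_1)|^2+|\eta(t_2)|^2)$.

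Let $w=X^{-1}\eta=m\times X^TXz$. The norms of $w,z,b,\eta$ are comparable up to $K^C$. Hence
\begin{equation}\label{peak}
|w(t)|\le K^C(|w(t_1)|+|w(t_2)|)\qquad\text{for }t_1\le t\le t_2 .
\end{equation}
The equation $\dot w=\mu z$ is a linear system on $m^\perp$. Its matrix is a product of a symmetric and a skew matrix, so it is traceless.

Choose solutions $w_\pm$ which are orthonormal at time $0$ and orthogonal at time $T$, with $|w_-(T)|\le1$. By \eqref{peak}, $|w_-|\le K^C$. The Wronskian has modulus one, so $|w_+|\ge K^{-C}$. Applying \eqref{peak} with $t_1=0$, we get $|w_+(s)|\le K^C|w_+(t)|$ for $s\le t$. By reduction of order, the derivative of $w_+\cdot w_-/|w_+|^2$ is at most $K^C|w_+|^{-2}$ in modulus. Integrating from $T$ gives $|w_+||w_-|\le K^C$. Therefore every solution $w=c_+w_++c_-w_-$ satisfies
\[
|c_\pm w_\pm(s)|\le K^C|w(s)|,\qquad|c_-w_-(t)|\le K^C|w(s)|\quad\text{for }s\le t .
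\]
In case a), we replace the given wave by its component $c_+w_+$, and put $G=|c_+w_+|>0$. This changes the wave by at most $K^{C-S}$ on $[t_0,T]$, and $G\le K^{C-S}$ on $[0,t_0]$. In case b), we keep the wave and put $G=1$. In both cases $G\le K^C$ and $|z|\le K^CG$. The propagator of \eqref{amp} from $s$ to $t\ge s$ is bounded by $K^CG(t)/G(s)$.

\emph{Step 2: smoothing.} Extend $X$ and $F$ to $\R^3$ by Stein's operator. Convolve them in space, at scale $K^{-2}$, with a kernel whose moments of orders $1,\dots,S$ vanish. The $C^{S-3}$ norms of $\partial_t^iX$, $i\le2$, and the $H^{S-3}$ norm of $F$ are $O(K^S)$. So the results $\tilde X,\tilde F$ satisfy, for $i\le2$ and all $\alpha$,
\begin{equation}\label{moll}
\begin{gathered}
\|\partial_t^i(\tilde X-X)\|_{C^1}+\|\tilde F-F\|_{C^1}\le K^{C-S},\\
|\partial_t^i\partial^\alpha\tilde X|+k^2|\partial^\alpha\tilde F|\le c_\alpha K^{C+2|\alpha|}.
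\end{gathered}
\end{equation}
Since $\nabla F-\nabla F^T=-X^T(H-H^T)X$, this proves $|H-H^T|\le1/K$. Let $\tilde\cL$ and $\tilde H$ be defined with $\tilde X$ in place of $X$.

Let $\ell=K^{-C_4}$, with $C_4$ large and absolute. For $|a|\le\ell$, let $z(t,a)\in m^\perp$ solve $\Pi\tilde\cL z=0$ with the initial value of the wave from Step 1. By Duhamel's formula, the propagator bound of Step 1 persists for these labels. Moreover, $z(\cdot,a)$ and its time derivative differ from those of that wave by at most $K^C\ell G$, with $C$ independent of $C_4$.

Let $R=K^{C_5}$, with $C_5\ge C_4$ large and absolute. We consider functions of $(t,a,\vartheta)$ which are $2\pi$-periodic in $\vartheta$. We write $E=\cO(\rho)$ if
\[
|\partial_\vartheta^lY_1\cdots Y_jE|\le c\,\rho\,R^{\,l+j+i}
\]
for all $l$ and all fixed smooth vector fields $Y_1,\dots,Y_j$ on $\overline D$, where $i$ is the number of these fields that are not tangent to $\partial D$. The constant $c$ may depend on $l$ and on the fields. These bounds multiply, and a derivative costs at most $R^2$.

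\emph{Step 3: two linear problems.}

(L1) Let $E=\cO(\rho G)$ be supported in $|a|\le\ell$ and have zero mean in $\vartheta$. The solution $V\in m^\perp$ of $\Pi\tilde\cL V=\Pi E$, $V(0)=0$, has the same two properties, and $V,\dot V=\cO(K^C\rho G)$. This follows from Duhamel's formula by induction on the number of derivatives. Indeed, each derivative falling on a coefficient costs a factor $K^C\le R$.

(L2) Let $E=\cO(\rho)$ be independent of $\vartheta$. Then there is a divergence-free field $\bar Z$, tangent to $\partial D$, such that $\tilde\cL\bar Z-E$ is a gradient and $\bar Z,\partial_t\bar Z=\cO(K^C\rho)$.

To prove (L2), we first consider a Neumann problem. Let $\mathcal V$ be a Hilbert space, and let $\mathcal G(a):(\mathcal V^*)^3\to\mathcal V^3$ be coercive with constant $K^{-C}$, with $|\partial^\alpha\mathcal G|\le c_\alpha K^{C(1+|\alpha|)}$. By the Lax--Milgram theorem there is $\psi\in H^1(D;\mathcal V^*)$ with
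\begin{equation}\label{Neu}
\int_D\langle\mathcal G(\nabla\psi-E),\nabla\psi'\rangle\,da=0\qquad\text{for all }\psi'\in H^1(D;\mathcal V^*).
\end{equation}
We claim that $E=\cO(\rho)$ implies $\nabla\psi=\cO(K^C\rho)$, with values measured in $\mathcal V^*$. The flows of tangent fields preserve $D$, so we may take difference quotients of \eqref{Neu} along them. Each commutator has fewer derivatives on $\psi$, and costs at most $K^C\le R$ for each derivative saved. By induction,
\[
\|Y_1\cdots Y_j\nabla\psi\|_{L^2}\le cK^C\rho R^j\qquad\text{for tangent }Y_1,\dots,Y_j .
\]
Near $\partial D$, the normal-normal block of $\mathcal G$ is coercive. The equation thus expresses the second normal derivative of $\psi$ through $\nabla\psi$, its tangential derivatives, $E$ and $\nabla E$, with coefficients of size $K^C$. By a second induction, each normal derivative costs at most $R^2$. Sobolev embedding proves the claim.

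Now take $\mathcal V=H_0^1(0,T)$, normed by $\|\dot y\|_{L^2}$. For $y\in\mathcal V^3$ and $x=\tilde Xy$ we have $\tilde\cL\dot y=\tilde X^T(\ddot x+\tilde Hx)$. Since $|x(t)|^2\le(T-t)\int|\dot x|^2$ and $\cB\le1/4$, at every label
\[
-\int_0^T\tilde\cL\dot y\cdot y=\int_0^T\big(|\dot x|^2-x\cdot\tilde Hx\big)\ge\frac12\int_0^T|\dot x|^2\ge K^{-C}\|y\|_{\mathcal V}^2 .
\]
Let $\mathcal G(a)$ be the inverse of $y\mapsto-\tilde\cL\dot y$, and let $\psi$ solve \eqref{Neu}. Then $y=\mathcal G(\nabla\psi-E)$ is divergence-free and tangent. The field $\bar Z=\dot y$ solves $\tilde\cL\bar Z=E-\nabla\psi$, with the required bound in $L^2(0,T)$. Next,
\[
\partial_t\bar Z=(\tilde X^T\tilde X)^{-1}\big(E-2\tilde X^T\partial_t\tilde X\,\bar Z-\nabla\psi\big)
\]
is divergence-free and tangent. This is again a problem of the form \eqref{Neu}, with $\mathcal G=(\tilde X^T\tilde X)^{-1}$. With $\mathcal V=L^2(0,T)$, it bounds $\partial_t\bar Z$ in $L^2(0,T)$. Since $\int_0^T\bar Z=0$, this bounds $\bar Z$ uniformly in time. With $\mathcal V=\R$, it then bounds $\partial_t\bar Z$ at each time. This proves (L2).

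\emph{Step 4: the expansion.} Let $\nabla_k=\nabla+km\,\partial_\vartheta$. For $V\in m^\perp$ with zero mean in $\vartheta$, put
\[
\mathcal TV=-k^{-1}\nabla_k\times(m\times\partial_\vartheta^{-1}V)=V-k^{-1}\nabla\times(m\times\partial_\vartheta^{-1}V).
\]
We look for $Z=\bar Z+\mathcal TV$, so that $\nabla_k\cdot Z=0$, with a small residual
\[
\mathcal R(Z)=\tilde F+\tilde\cL Z+\tilde X^T(Z\cdot\nabla_k)(\tilde XZ).
\]
We say that the residual has \emph{size $\rho$} if, modulo a $\nabla_k$-gradient, its mean in $\vartheta$ is $\cO(\rho)$, and its oscillating part is $\cO(\rho G)$ and supported in $|a|\le\ell$. For $\psi$ with zero mean, we use
\begin{equation}\label{grad}
m\psi=\nabla_k(k^{-1}\partial_\vartheta^{-1}\psi)-k^{-1}\nabla\partial_\vartheta^{-1}\psi .
\end{equation}

Choose an odd periodic $\phi$ with $-\ell\le\phi'\le1=\phi'(0)$ and $|\phi^{(j)}|\le c_j\ell^{-j}$. For instance, $\phi'$ can be a bump of width $\ell$ minus its mean, normalized at $0$. Let $0\le\chi\le1$ be a smooth cutoff in the unit ball with $\chi(0)=1$. We start from
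\[
\bar Z=0,\qquad V=V_0=k^{-1}\chi(a/\ell)\phi(\vartheta)z(t,a).
\]
Throughout the iteration, $Z$ and $km\cdot Z$ are $\cO(K^C/k)$, and their oscillating parts are $\cO(K^CG/k)$. By \eqref{moll} and \eqref{grad}, the initial residual has size $K^Ck^{-2}$.

Suppose that the residual has size $\rho\le K^Ck^{-2}$, with mean $\bar E$ and oscillating part $E$. Apply (L2) to $-\bar E$, and call the solution $\bar Z'$. Then apply (L1) to
\[
-E-k(m\cdot\bar Z')\tilde X^T\tilde X\,\partial_\vartheta Z=\cO(K^C\rho G),
\]
which has zero mean, and call the solution $V'$. Replace $Z$ by $Z+Z'$, where $Z'=\bar Z'+\mathcal TV'$.

The remaining linear terms have size $K^C\rho/k$, by \eqref{grad} and the formula for $\mathcal T$. The remaining terms bilinear in $(Z,Z')$ have the same size, because $km\cdot\mathcal TV'=\cO(K^C\rho G)$. The term quadratic in $Z'$ has size $K^Ck\rho^2\le K^C\rho/k$. Here we used that the oscillating part of a product contains an oscillating factor, and that $G\le K^C$. Each step thus gains a factor $K^C/k\le1/K$, with $C$ independent of the step. After $S$ steps the residual has size $K^{-S}$, and
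\begin{equation}\label{Z}
Z-V_0,\ \partial_t(Z-V_0)=\cO(K^Ck^{-2}),\qquad\mathcal TV=\cO(K^CG/k).
\end{equation}

\emph{Step 5: the new flow.} The field $Z_k(t,a)=Z(t,a,km\cdot a)$ is divergence-free and tangent to $\partial D$. Let $\Psi$ be its flow, and let $\Phi'=\Phi\circ\Psi$. The chain rule gives
\[
(X')^T\ddot\Phi'=\nabla\Psi^T\big[X^T\ddot\Phi+\cL Z_k+X^T(Z_k\cdot\nabla)(XZ_k)\big]\circ\Psi .
\]
Gradients pull back to gradients. Step 4 and \eqref{moll} therefore yield $\|F'\|_{L^2}\le K^{C-S}\le(K')^{-2M-2}$.

The map $\Psi(t,a)$ is the first component, evaluated at $(a,km\cdot a)$, of the flow of $(Z,km\cdot Z)$ in the variables $(a,\vartheta)$. This field and its time derivative are $\cO(K^C/k)$. So its flow differs from the identity by a map whose derivatives of order $j$ in $(a,\vartheta)$ are at most $c_jK^Ck^{-1}R^{2j}$, also after one or two time derivatives. Hence $|\partial_t^i\partial^\alpha\Psi|\le c_\alpha(K^Ck)^{i+|\alpha|}$ for $i\le2$. Since $K'=k^2$, the chain rule completes the proof of ii), and shows that $\Phi'$ is an $(M,K')$-flow.

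By \eqref{Z} we also have, with up to two time derivatives,
\[
\Psi=a+O(K^C/k),\qquad\nabla\Psi=\operatorname{Id}+\chi(a/\ell)\phi'(km\cdot a)\int_0^tz(r,a)\,dr\otimes m+O(K^C/k).
\]
Let $s=\chi(a/\ell)\max\{\phi'(km\cdot a),0\}$. If $s=0$, then $X'=X+O(K^C\ell)$. Otherwise $|a|\le\ell$, and
\[
X'(t,a)=X(t,0)(\operatorname{Id}+s\,y\otimes m)+O(K^C\ell),\qquad y=\int_0^tX(r,0)^{-1}b(r)\,dr\in m^\perp .
\]
Both expansions hold with two time derivatives, and $C$ is independent of $C_4$. At the label $0$ we have $(Xy)''=-HXy+\pi\xi$. So the main term changes $A$ by $s\,b\otimes\xi$ and $H$ by $-s\pi\,\xi\otimes\xi$. Together with Step 1, this proves i) if $C_4$ is large.

Finally, $u'-u=(XZ_k)\circ\Phi^{-1}$. In case a), $G\le K^{C-S}$ on $[0,t_0]$. There \eqref{Z} gives
\[
\|Z_k\|_{C^j}\le c_j\big(K^Ck^{-2}R^{2j}+K^{C-S}k^{2j}\big)\le K^{-M}\qquad\text{for }j\le\sqrt M .
\]
This proves iii).
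\end{proof}

\end{document}
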